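\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,a4wide,hyperref}

\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\hb}{\mathsf{b}}
\newcommand{\hc}{\mathsf{c}}
\newcommand{\hi}{\mathsf{i}}
\newcommand{\hq}{\mathsf{q}}
\newcommand{\tc}{\widetilde{\mathsf{c}}}
\newcommand{\lb}{[\![}
\newcommand{\rb}{]\!]}
\newcommand{\ve}{\varepsilon}
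\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\REnd}{REnd}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\IndCoh}{IndCoh}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{subsection}

\title[Categorical $p$-adic local Langlands for $\GL_2(F)$]{A categorical $p$-adic local Langlands correspondence for finitely presented representations of $\GL_2(F)$ of finite length}
\author{Claude}
\date{Autonomous unpublished manuscript}

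\begin{document}

\begin{abstract}
Let $F\neq\Qp$ be an unramified extension of $\Qp$, with $p\geq5$. We embed the category of complexes of smooth $\GL_2(F)$-representations whose cohomology is finitely presented and of finite length into the derived category of coherent sheaves on the moduli stack of two-dimensional representations of $\mathrm{Gal}(\overline F/F)$. All types of block are covered, including that of the trivial and Steinberg representations. A version for unitary Banach representations holds for every $p$ and every $F$ of degree at least $3$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper extends the categorical $p$-adic local Langlands correspondence of Johansson, Newton and Wang-Erickson \cite{JNW} from $\GL_2(\Qp)$ to $\GL_2(F)$, on the class of representations that they propose for this purpose. Throughout, $F$ is an extension of $\Qp$ of degree $d\geq2$, and $G=\GL_2(F)$.

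\subsection{Local results}\label{ss:results}

We begin with some background. Let $\OO$ be the ring of integers of a finite extension $L/\Qp$, and fix a continuous character $\zeta:F^\times\to\OO^\times$. Let $\fX$ be the algebraized moduli stack of two-dimensional representations of $\Gamma_F=\mathrm{Gal}(\overline F/F)$ with determinant $\zeta\ve$, where $\ve$ is the cyclotomic character. For the field $\Qp$ and $p\geq5$, the main theorem of \cite{JNW} embeds the derived category of locally admissible representations with central character $\zeta$ into $\IndCoh(\fX)$. Its authors expect an extension to $\GL_n(F)$, and they suggest, as a first guess, that the source should be built from the representations which are both finitely presented and of finite length.

Let $\D$ be the derived $\infty$-category of smooth representations of $G$ on torsion $\OO$-modules with central character $\zeta$. Let $\cP_\OO\subset\D$ be the full subcategory of bounded complexes whose cohomology is finitely presented and of finite length. As in \cite{JNW}, we only consider absolutely irreducible constituents; the others become so after enlarging $L$. By \cite{BL,Sch,Wu,Sho}, $\cP_\OO$ is the thick subcategory generated by the mod $p$ principal series and the characters of $G$. Our main result is the following.

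\begin{theorem}\label{thm:A}
Let $p\geq5$ and let $F$ be unramified. There is an exact, $\OO$-linear, fully faithful functor
\[
\fA:\cP_\OO\longrightarrow\D^b_{coh}(\fX),
\]
and hence an embedding $\Ind(\cP_\OO)\to\IndCoh(\fX)$. It takes parabolic induction to the spectral Eisenstein series functor \eqref{eq:Eis}.
\end{theorem}

Morphisms in $\cP_\OO$ are computed among all smooth representations. This matters: there are extensions of degree $d$ between principal series which the derived category of the abelian category of finitely presented finite length representations does not see.

With $p$ inverted we need no restriction on $p$ or on the ramification. Let $\cP_L$ be the derived category generated by the unitary Banach principal series and the unitary characters; see the conventions below.

\begin{theorem}\label{thm:B}
Let $p$ be any prime and $F$ any extension of degree $d\geq3$. There is an exact, $L$-linear, fully faithful functor $\cP_L\to\D^b_{coh}(\fX[1/p])$ which takes parabolic induction to \eqref{eq:Eis}.
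\end{theorem}

We compute the images of the irreducible representations in \S\ref{ss:irr}. In \S\ref{ss:montreal} we derive from $\fA$ an exact functor to representations of $\Gamma_F^d$, by the formula which recovers Colmez's Montr\'eal functor in \cite{JNW}.

\subsection{The proof}

Both sides decompose according to unordered pairs $\fB=\{\chi_1,\chi_2\}$ of characters with $\chi_1\chi_2=\zeta\ve$. The characters are taken mod $p$ in Theorem \ref{thm:A} and are $p$-adic in Theorem \ref{thm:B}. We call such pairs \emph{blocks}, and name the three types as in \cite{Pas}:
\begin{enumerate}
\item \emph{generic}: $\chi_1\chi_2^{-1}\neq1,\ve^{\pm1}$;
\item \emph{non-generic I}: $\chi_1=\chi_2$;
\item \emph{non-generic II}: $\chi_1\chi_2^{-1}=\ve^{\pm1}$. Up to twist, this is the block of the trivial and Steinberg representations.
\end{enumerate}

As in \cite{JNW}, we match the endomorphism algebras of generators. Over $\Qp$ these are ordinary rings, which Pa\v sk\=unas computed using the Montr\'eal functor. For $d\geq2$ they are dg algebras, and we have no functor with which to compare them. We therefore characterize them. In \S\ref{ss:defs} we list a few properties of a dg algebra, and in \S\ref{sec:rigid} we prove that these determine it up to quasi-isomorphism.

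On the Galois side the properties follow from explicit presentations of the stacks. On the side of $G$ they follow from the geometric lemma and from Poincar\'e duality for compact $p$-adic Lie groups. The essential points are that two secondary operations are units on both sides: a connecting map of degree $d+1$ in non-generic case I, and a triple Massey product with values in $H^{3d}(\PGL_2(F))$ in non-generic case II. When $d=2$ one further obstruction appears. We show that it vanishes by means of the Casimir operator.

\subsection{The assumptions on $F$}

We treat the two theorems together, over a coefficient ring $\Lambda\in\{\OO,L\}$. The embedding is constructed for each block satisfying the following condition, which is in force from \S\ref{sec:stacks} on.

\begin{assumption}\label{ass}
One of the following holds.
\begin{enumerate}
\item $\Lambda=L$ and $d\geq3$.
\item $\Lambda=\OO$ and $\mu_p\not\subset F$. If $\fB$ is of type non-generic II, we also require that $[F(\mu_p):F]>2$ and that $H^*(\SL_2(F),\F_p)$ be an exterior algebra on $d$ classes of degree $3$.
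\end{enumerate}
\end{assumption}

Let $F$ be unramified and $p\geq5$. Dotto and Le Hung \cite[Thm.~1.1]{DL} prove that $H^*(\SL_2(\OO_F),\F_p)$ is such an exterior algebra, and that it restricts isomorphically to the Iwahori subgroup. By the Mayer--Vietoris sequence of the tree, (2) then holds for every block.

\subsection{Relation to other work}

Emerton, Gee and Hellmann \cite{EGH} conjecture that all of $\D$ embeds into sheaves on the Emerton--Gee stack. For $\GL_2(\Qp)$ this is a theorem of Dotto, Emerton and Gee \cite{DEG}, which uses \cite{JNW} as an input. Dowd \cite{Dow} has extended the embedding of \cite{JNW} to $\GL_2(\mathbb Q_3)$. Computations of $\Ext$ algebras related to compact inductions, by Dotto, Le Hung and Won, are announced in \cite{DL}.

Our results fall short of the conjecture of \cite{EGH}. The category $\cP_\OO$ contains neither compact inductions nor supersingular representations. We only treat $n=2$, and we prove no local-global compatibility. Our functors come from obstruction theory, and we do not claim that they are canonical.

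Several ingredients are due to others. The Morita-theoretic strategy and the shape of the sheaves are modelled on \cite{JNW}. That induction should correspond to a twisted Eisenstein functor is familiar from the geometric Langlands program and from \cite{Hel}. The geometric lemma in natural characteristic is due to Emerton, Hauseux and Heyer \cite{Eme,Hau,Hey}. Lemma \ref{lem:duality} is an analogue of Schneider--Stuhler duality, and the descent of formality in Lemma \ref{lem:standard} uses Kaledin's class \cite{Lun}.

\subsection{Outline of the paper}

Section \ref{sec:stacks} describes the stacks and computes the endomorphisms of certain sheaves on them. Section \ref{sec:reps} carries out the parallel computations for $G$. Section \ref{sec:rigid} proves the uniqueness theorems, and Section \ref{sec:geom} deduces the main results.

\subsection*{Notation and conventions}

We write $\varpi$ for a uniformizer of $\OO$, $\F$ for $\OO/\varpi$, and $\kappa\in\{\F,L\}$ for the residue field of $\Lambda$. Characters of $\Gamma_F$ are identified with unitary characters of $F^\times$, with uniformizers corresponding to geometric Frobenii. Let $B=TN$ be the upper triangular Borel subgroup of $G$, and $Z$ the centre. All $\Ext$ groups are taken with fixed central character. Thus $T$ behaves like $T/Z=F^\times$, and compact open subgroups are taken modulo $Z$.

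A unitary Banach representation with unit ball $\Pi^\circ$ gives the object $(\Pi^\circ\otimes L/\OO)[-1]$ of $\D$. Invert $p$ in the mapping complexes of $\D$ and pass to the idempotent completion. Then $\cP_L$ is the thick subcategory generated by the objects coming from continuous inductions of unitary characters $T\to L^\times$ and from unitary characters of $G$.

Complexes are graded cohomologically. Tensor products and operations on sheaves are derived. The \emph{top degree} of a complex is the largest degree in which it has cohomology. We compose morphisms from left to right, so $\RHom(X,Y)$ is a $(\REnd X,\REnd Y)$-bimodule. For a $\Lambda$-algebra $A$ we put $A^e=A\otimes_\Lambda A^{op}$. For a graded module $M$, we write $M\langle j\rangle$ for $M$ with all degrees raised by $j$.

\section{Stacks of Galois representations and coherent sheaves}\label{sec:stacks}

\subsection{Presentations of the stacks}

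The stack $\fX$ is a disjoint union of $\SL_2$-quotient stacks, each of finite type over a pseudodeformation ring; see \cite{WE} and \cite[\S2]{JNW}. A block $\fB=\{\chi_1,\chi_2\}$, with $\kappa$-valued characters, defines a maximal ideal $\m$ of one of these rings if $\Lambda=\OO$, and of its generic fibre if $\Lambda=L$. Let $\fX_\fB$ be the base change of $\fX$ to the completion at $\m$. Let $\D^b_\m(\fX_\fB)$ be the category of bounded coherent complexes whose cohomology is killed by a power of $\m$. It depends only on the $\m$-adic completion of $\fX_\fB$.

Put $R=\Lambda\lb a_0,\dots,a_d\rb$ and $\fa=(a_0,\dots,a_d)$. The deformation ring of $\chi_i$ over $\Lambda$ is isomorphic to $R$. Let $\bR$ be the product of these rings over the \emph{set} $\{\chi_1,\chi_2\}$, and let $s$ be the involution of $\bR$ given by $\chi\mapsto\zeta\ve\chi^{-1}$. In non-generic case I we have $\bR=R$, and we choose coordinates with $s(a_i)=-a_i$. Otherwise $\bR=R\times R$, and $s$ exchanges the factors.

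Consider the stack of representations $V$ together with a stable line $\ell\subset V$. It has a map $\mathrm{pr}$ to $\fX_\fB$, and a map $\mathrm{gr}$ to $\Spec\bR$ which records the character on the line bundle $\mathcal Q=V/\ell$. For $M$ in the bounded derived category $\D^b_{fl}(\bR)$ of finite length modules, we set
\begin{equation}\label{eq:Eis}
\Eis(M)=\mathrm{pr}_*\bigl(\mathcal Q^{\otimes d}\otimes\mathrm{gr}^*M\bigr)\in\D^b_\m(\fX_\fB).
\end{equation}

After twisting, we assume that $\chi_1=\chi_2=\zeta\ve=1$ in non-generic case I, and that $\chi_1=\zeta=1$ and $\chi_2=\ve$ in non-generic case II.

\begin{proposition}\label{prop:models}
The completion of $\fX_\fB$ is isomorphic to the completion of the following stack at the maximal ideal of invariant functions defined by the origin. Here $\deg b_i=2$ and $\deg c_i=-2$.
\begin{enumerate}
\item Generic case: $[\Spec R[b_1,\dots,b_d,c_1,\dots,c_d]/\mathbb G_m]$.
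\item Non-generic case I: $[\mathfrak{sl}_2^{\,d+1}/\SL_2]$.
\item Non-generic case II: $[\Spec\bigl(R[b_0,\dots,b_d,c_1,\dots,c_d]/(\sum a_ib_i)\bigr)/\mathbb G_m]$.
\end{enumerate}
In (1) and (3), the stack of pairs $(V,\ell)$ is the disjoint union of $\{c=0\}$, where $V/\ell$ deforms $\chi_1$, and $\{b=0\}$. The map $\mathrm{gr}$ is given by the $a_i$. In (3), the locus $a=b=c=0$ is the representation $1\oplus\ve$. In (2), the pairs form the stack of tuples of matrices with a common stable line, and $\mathrm{gr}$ is given by the eigenvalues on the quotient.
\end{proposition}

\begin{proof}
In the multiplicity free cases, $\fX_\fB=[\Spec S/\mathbb G_m]$ for a graded ring $S$ whose graded pieces are finite over the complete local ring $S_0$ \cite[\S2.3]{JNW}. The completion of $S$ at the closed point is the versal deformation ring of $\rho=\chi_1\oplus\chi_2$. Hence $S$ has homogeneous topological generators dual to $H^1(\Gamma_F,\mathrm{ad}^0\rho)$ and relations dual to $H^2(\Gamma_F,\mathrm{ad}^0\rho)$. Over $\kappa$, the quadratic parts of the relations are dual to the cup product; compare \cite[\S3.4]{JNW}. Local duality and the Euler characteristic formula now give (1).

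In case (3) there is one relation, of degree $2$. It can be written $\sum g_ib_i$ with $g_i$ of degree $0$. The pairing $H^1(\kappa)\times H^1(\ve)\to H^2(\ve)$ is perfect, so we may take the $g_i$ as the coordinates $a_i$. The extensions of $1$ by $\ve$ over $\Lambda$ form a family on which the $b_i$ are free variables. Thus the $a_i$ vanish at $1\oplus\ve$.

Consider (2) with $\Lambda=\OO$. The maximal pro-$p$ quotient of $\Gamma_F$ is free of rank $d+1$. As in \cite[\S3.3]{JNW}, the completed stack is therefore the completion of $[\SL_2^{d+1}/\SL_2]$ along the simultaneously unipotent tuples. The map $g\mapsto(g-g^{-1})/2$ identifies this with the stated completion, compatibly with stable lines. For $\Lambda=L$, the stack is smooth at $\rho$, with stabilizer $\SL_2$ and tangent space $\mathfrak{sl}_2^{d+1}$, and we apply the slice theorem \cite{AHR}. The stack of pairs and the map $\mathrm{gr}$ are defined intrinsically by maps from $[\mathbb A^1/\mathbb G_m]$, so they are carried along.
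\end{proof}

From now on we compute on these models. In case (2) we extend scalars to the completed ring of invariants. Then \eqref{eq:Eis} also makes sense for $M=\bR$.

\subsection{Two kinds of dg algebras}\label{ss:defs}

We now state the properties that will be verified on both sides. Put $\ft=(\fa/\fa^2)^*$, and let $\bR_s$ be the bimodule $\bR$ with one action twisted by $s$. Koszul resolutions give
\begin{equation}\label{eq:koszul}
\Ext^j_{\bR^e}(\bR,\bR)=\bR\otimes\textstyle\bigwedge^j\ft,\qquad
\Ext^j_{\bR^e}(\bR_s,\bR)=\begin{cases}\Lambda&\text{if }\bR=R\text{ and }j=d+1,\\0&\text{otherwise.}\end{cases}
\end{equation}
All our bimodules are derived complete, so it does not matter whether $\bR^e$ is completed.

\begin{definition}\label{def:ps}
A \emph{principal series algebra} is a dg $\Lambda$-algebra $\cA$ whose only cohomology is $H^0(\cA)=\bR$ and $H^d(\cA)\cong\bR_s$. If $\bR=R$, we require that the class $e\in\Ext^{d+1}_{R^e}(R_s,R)=\Lambda$ of the triangle $R\to\cA\to R_s[-d]$ be a unit.

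Suppose that $\Lambda=\OO$, and let $y$ be a maximal ideal of $\bR[1/p]$ with $sy\neq y$. Let $\cA_y$ be the completion of $\cA[1/p]$ at $\{y,sy\}$. We call $\cA$ \emph{central at $y$} if the image of $\HH^0(\cA_y)\to H^0(\cA_y)$ contains a function whose differential at $y$ is non-zero.
\end{definition}

For non-generic case II we need three objects $I_+,I_-,U$ of a $\Lambda$-linear stable $\infty$-category. We regard $\Lambda$ as the $R$-module $R/\fa$, and impose the following condition.
\begin{enumerate}
\item[(S1)] We have $\REnd(I_\pm)=R$ and $\RHom(I_+,U)=\RHom(U,I_-)=0$. The bimodules $\hb=\RHom(I_+,I_-)$ and $\hc=\RHom(I_-,I_+)$ are isomorphic to $R[-d]$. As $R$-modules,
\[
\hi=\RHom(U,I_+)\cong\Lambda[-d-1],\qquad\hq=\RHom(I_-,U)\cong\Lambda[-d].
\]
The cohomology of $H=\REnd(U)$ is an exterior algebra on classes $\psi_1,\dots,\psi_d$ of degree $3$.
\end{enumerate}
There is a tautological map $U\to\RHom_R(\hi,I_+)\cong I_+\otimes_R\Lambda$, and it generates the module of such maps. Let $U'$ be its cofibre. We impose two more conditions.
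\begin{enumerate}
\item[(S2)] $\RHom(I_-,U')=0$. Equivalently, composition gives an isomorphism $\hq\cong\RHom_R(\hi,\hc)$.
\item[(S3)] Composition $\Ext^{2d+1}(U',I_-)\otimes\Ext^d(I_-,U)\to\Ext^{3d+1}(U',U)$ is an isomorphism. (By (S1), these three modules are free of rank one, and the last is $H^{3d}(H)$.)
\end{enumerate}

The two vanishing statements in (S1) give two null-homotopies of the composition $\hi\otimes_R\hb\otimes_R\hq\to H$. Their difference is a map of $H$-bimodules
\[
\beta:\hi\otimes_R\hb\otimes_R\hq\,[1]\longrightarrow H.
\]
Suppose that $H$ is formal, and that $\hi\cong\Lambda[-d-1]$ as an $(H,R)$-bimodule, with $H$ acting through its augmentation. Then (S2) identifies $\hq$ in the same way, and $\beta$ becomes an element of degree $0$ in
\[
E=\Ext^*_{H^e}\bigl((\Lambda\otimes_R\Lambda)[-3d],H\bigr)=\textstyle\bigwedge^*\ft\otimes\Lambda[x_1,\dots,x_d],\qquad\deg\ft=1,\quad\deg x_j=-2.
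\]
Here we used $\RHom_H(\Lambda,H)=\Lambda[-3d]$ and $\Ext_H^*(\Lambda,\Lambda)=\Lambda[x_1,\dots,x_d]$. We call the triple \emph{standard} if such identifications exist and $\beta$ is a scalar.

\begin{definition}
A \emph{Steinberg triple} is a triple satisfying (S1)--(S3) which becomes standard after inverting $p$.
\end{definition}

\subsection{Non-generic case I}

\begin{proposition}\label{prop:galI}
In non-generic case I, $\REnd(\Eis R)$ is a principal series algebra. If $\Lambda=\OO$, it is central at every $y$ with $sy\neq y$.
\end{proposition}

\begin{proof}
Put $n=d+1$ and $W=\mathfrak{sl}_2^n$. By flat base change we may work before completing, with $R$ replaced by $\Lambda[a_0,\dots,a_d]$. The space $\widetilde W\subset W\times\mathbb P^1$ of pairs is the zero locus of a regular section of $T_{\mathbb P^1}^{\oplus n}=\OO(2)^{\oplus n}$. So the relative dualizing complex of $\mathrm{pr}$ is $\OO(2d)[-d]$. Since $\mathcal Q=\OO(1)$, duality and base change give
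\[
\REnd(\Eis R)=R\Gamma\bigl([(\widetilde W\times_W\widetilde W)/\SL_2],\ \OO(d)\boxtimes\OO(d)\bigr)[-d],
\]
where the fibre product is derived.

Fix the first line to be $\ell_0$, with stabilizer $\check B=\check T\check N$. The stack above becomes the derived zero locus of $n$ vector fields on $[(\mathrm{Lie}(\check B)^n\times\mathbb P^1)/\check B]$. Its Koszul resolution has, in degree $-j$, a sum of copies of $\mathcal L_j=\OO(d)|_{\ell_0}\otimes\OO(d-2j)$. The line $\OO(d)|_{\ell_0}$ has weight $-d$. Hence all weights of $R\Gamma(\mathbb P^1,\mathcal L_j)$ are $\leq0$ for $0\leq j\leq n$. The coordinates on $\check N$ and on $\mathrm{Lie}(\check N)$ have negative weight. The cobar complex computing $\check B$-cohomology therefore reduces to its part of weight $0$. In other words, we may replace $\mathrm{Lie}(\check B)^n/\check B$ by $\mathrm{Lie}(\check T)^n/\check T$.

Let $\ell_\infty$ be the other $\check T$-fixed line. The vector fields are now $2a_i$ times the Euler field, and $\mathcal L_j=\OO((d-j)\ell_0-j\ell_\infty)$ equivariantly. Let $K\simeq\Lambda$ be the Koszul complex of $a_0,\dots,a_d$ over $R$. The invariant sections of our complex are:
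\begin{itemize}
\item on $\mathbb P^1\smallsetminus\{\ell_0,\ell_\infty\}$, the complex $K$;
\item on $\mathbb P^1\smallsetminus\{\ell_\infty\}$, the subcomplex $K_{\leq d}$ of terms with $j\leq d$;
\item on $\mathbb P^1\smallsetminus\{\ell_0\}$, the term with $j=0$.
\end{itemize}
On the second chart the two actions of $R$ agree, and on the third they differ by $s$. So the cohomology is $\fib(K_{\leq d}\oplus R_s\to K)$. As $K/K_{\leq d}=R[d+1]$, this is an extension of $R_s$ by $R[d]$. Its class is the composite $R_s\to\Lambda\to R[d+1]$, in which the second map generates $\Ext^{d+1}_R(\Lambda,R)$. Since $R\otimes_{R^e}R_s=\Lambda$, the composite generates $\Ext^{d+1}_{R^e}(R_s,R)$. Thus $e$ is a unit.

Finally, the invariant functions $\mathrm{tr}(X_iX_j)$ on $W$ are central, and they act as $2a_ia_j$.
\end{proof}

\subsection{The generic case and non-generic case II}

Write the graded ring of Proposition \ref{prop:models} as $S=S'\otimes\Lambda[c]$, and set
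\[
I_+=S/(c)\langle d\rangle,\qquad I_-=S/(b)\langle-d\rangle,
\]
so that $\Eis\bR=I_+\oplus I_-$. In non-generic case II we also set $U=S/(a,c)\langle d+2\rangle[1]$.

\begin{proposition}\label{prop:galII}
The algebra $\REnd(I_+\oplus I_-)$ is a principal series algebra, and it is central at every $y$ if $\Lambda=\OO$. In non-generic case II, $(I_+,I_-,U)$ is a Steinberg triple, and $U'=S/(a,c)\langle d\rangle$.
\end{proposition}

\begin{proof}
Everything is $R$-linear, which gives centrality. Morphisms from $M\langle j\rangle$ to $M'\langle j'\rangle$ on the stack form the part of $\RHom_S(M,M')$ of internal degree $j-j'$. We compute them by the K\"unneth formula. Over $\Lambda[c]$ we have
\[
\Ext^*(\Lambda,\Lambda)=\textstyle\bigwedge(\theta_1,\dots,\theta_d),\qquad\RHom(\Lambda,\Lambda[c])=\Lambda\langle2d\rangle[-d],
\]
where $\theta_i$ has cohomological degree $1$ and internal degree $2$.

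Put $P_a=S'/(b)=R$. In both cases $\RHom_{S'}(P_a,S')=P_a\langle-2d\rangle[-d]$. Moreover $\RHom_{S'}(P_a,P_a)$ lies in internal degrees $\leq0$, and its part of internal degree $0$ is $R$. This proves the statement about $I_+\oplus I_-$.

In non-generic case II, put $P_b=S'/(a)=\Lambda[b]$. Let $(f,g)$ be either $(a,b)$ or $(b,a)$. By Tate's resolution (see \cite{Eis}), $\RHom_{S'}(S'/(f),M)$ is the complex
\[
M\otimes\textstyle\bigwedge(\partial_0,\dots,\partial_d)\otimes\Lambda[u],\qquad\text{with differential}\quad\sum f_i\,\partial_i\wedge{}+u\sum g_i\,\iota_i.
\]
Here $\iota_i$ is the contraction dual to $\partial_i$. The (cohomological, internal) degrees of $\partial_i$ and $u$ are $(1,-\deg f_i)$ and $(2,-2)$. We read off the following.
\begin{itemize}
\item $\Ext^*(P_a,P_b)$ is free over $\Lambda[u]$ on a class of degree $(d+1,-2d-2)$.
\item $\Ext^*(P_b,P_a)$ is free over $\Lambda[u]$ on a class of degree $(d+1,0)$.
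\item For $j\geq0$, the part of $\Ext^*(P_b,P_b)$ of internal degree $-2j$ is $\Lambda u^j$, because that part of the complex is the Koszul complex of $b$ on $\Lambda[b]$.
\end{itemize}
By adjunction we also have $\RHom(P_b,S')=P_b\langle2\rangle[-d]$. These formulas give (S1), with $\psi_i=u\theta_i$.

The complex $S'\otimes_R\Lambda$ has cohomology $P_b$ in degree $0$ and $P_b\langle2\rangle$ in degree $-1$. So $U\to I_+\otimes_R\Lambda$ is the truncation map, and $U'$ is as stated. Condition (S2) holds because $\Ext^*(P_a,P_b)$ vanishes in internal degree $-2d$.

For (S3), the composite in the variables $c$ is $\theta_1\cdots\theta_d$. We must show that the generators of $\Ext^{d+1}(P_b,P_a)$ and $\Ext^{d+1}(P_a,P_b)$ compose to a unit times $u^{d+1}$. Morphisms in the singularity category of $S'$ are obtained by inverting $u$. In that category $P_a$ and $P_b$ are the matrix factorizations $\bigotimes_i(b_i,a_i)$ and $\bigotimes_i(a_i,b_i)$, which agree up to shift. Hence both generators become isomorphisms there, and so does their composite.

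It remains to see that the triple is standard. Scaling the $c_i$ gives a further grading, in which $R$ has weight $0$ and each $\psi_i$ has weight $1$. Then $H^{3j}(H)$ is pure of weight $j$, so $H$ is formal. The obstructions to identifying the bimodule $\hi$ with $\Lambda[-d-1]$ have weight $0$ and lie in the ideal $(x_1,\dots,x_d)$ of $E$. They vanish, since each $x_j$ has weight $-1$. Finally, $\beta$ is homogeneous. Its constant term is the composition in (S3) (see the proof of Lemma \ref{lem:standard}), which is non-zero. So $\beta$ is a scalar.
\end{proof}

\section{Representation theory of $\GL_2(F)$}\label{sec:reps}

A finite length $\bR$-module $M$ is a representation of $T$ through $\chi^{univ}\otimes\zeta(\chi^{univ})^{-1}$. This identifies $\D^b_{fl}(\bR)$ with a full subcategory of the derived category of $T$, with $p$ inverted if $\Lambda=L$. Induction gives a functor $\Ind_B^G:\D^b_{fl}(\bR)\to\cP_\Lambda$.

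We apply this functor to the local cohomology complex of $\bR$ at its maximal ideals, and obtain an object $I\in\Ind(\cP_\Lambda)$. It satisfies $I\otimes_\bR M=\Ind_B^GM$ for $M\in\D^b_{fl}(\bR)$. Statements below with coefficients in $\OO$ or $L$ are obtained from those over $\OO/\varpi^j$ by passing to the limit and then inverting $p$.

\subsection{The geometric lemma}

Let $w$ be the non-trivial Weyl element, and put $M^s=M^w\otimes(\ve\otimes\ve^{-1})$. On $\bR$-modules this is the twist by $s$. The following result is proved in \cite{Hey} over a field; we recall the argument.

\begin{proposition}\label{prop:geom}
For $M,M'$ of finite length there is a natural triangle
\[
\RHom_T(M,M')\to\RHom_G(\Ind_B^GM,\Ind_B^GM')\to\RHom_T(M^s,M')[-d].
\]
Consequently the cohomology of $\REnd(I)$ consists of $\bR$ in degree $0$ and $\bR_s$ in degree $d$.
\end{proposition}

\begin{proof}
The middle term is $\RHom_B(\Ind_B^GM,M')$, and the Bruhat decomposition gives an exact sequence
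\begin{equation}\label{eq:bruhat}
0\to\ind_T^BM^w\to\Ind_B^GM\to M\to0.
\end{equation}
The group $N$ is the union of the lattices $N_j=p^{-j}\OO_F$. The restriction maps between their cohomology groups are divisible by $p$ in positive degrees, so $R\Gamma(N,M')=M'$. The representation $C_c^\infty(N)$ is compactly induced from $C^\infty(N_0)$. By Poincar\'e duality for $N_0$, the complex $\RHom_N(C_c^\infty(N),M')$ is thus $M'[-d]$ twisted by the orientation character, which is $\ve^{-1}\otimes\ve$. Now take $T$-cohomology.
\end{proof}

\subsection{A transversality lemma}

We use Lazard's theorems \cite{Laz} that a compact $p$-adic Lie group without $p$-torsion satisfies Poincar\'e duality, and that the mod $p$ cohomology of a uniform group is the exterior algebra on $H^1$.

\begin{lemma}\label{lem:trans}
Let $K$ be a uniform pro-$p$ group, and let $K',K''$ be closed uniform subgroups such that $K''$ acts simply transitively on $K/K'$. Put $r=\dim K''$, and let $\chi$ be a character of $K'$ over $A=\OO/\varpi^j$. Then $\Ext^k_{A[K]}(\Ind_{K'}^K\chi,A)$ vanishes for $k<r$, and for $k=r$ restriction to $K''$ is injective.
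\end{lemma}

\begin{proof}
By d\'evissage we may take $A=\F$ and $\chi=1$. The group in question is then dual to $H^{\dim K-k}(K',\F)$. So it vanishes for $k<r$, and for $k=r$ it is a line. Let $\eta\in H^r(K,\F)$ be the pullback of a generator along $\F\to\Ind_{K'}^K\F$. By construction, cup product with $\eta$ on $H^{\dim K'}(K,\F)$ is identified with restriction to $K'$.

Since $K=K''K'$, a dimension count gives $H^1(K,\F)=H^1(K',\F)\oplus H^1(K'',\F)$. Hence $\eta$ generates $\bigwedge^rH^1(K'',\F)$. In particular its restriction to $K''$ is non-zero.
\end{proof}

\subsection{The generic case and non-generic case I}

\begin{proposition}\label{prop:autI}
For every block, $\REnd(I)$ is a principal series algebra.
\end{proposition}

\begin{proof}
Only the condition on $e$ in non-generic case I remains. Let $M$ be the $\Lambda$-valued character with $M^s=M$, and twist \eqref{eq:bruhat} by $M^{-1}$. Let $\eta$ generate $\Ext^d_B(M^{-1}\otimes\ind_T^BM^w,\Lambda)$. Its image under the connecting map is a multiple of $e$. So it suffices to show that this image generates $H^{d+1}(T/Z,\Lambda)$.

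We restrict to $T/Z=F^\times$, and to sections supported on the $T$-stable affine line around the closed cell. The sequence becomes
\[
0\to C_c^\infty(F^\times)\to C_c^\infty(F)\to\Lambda\to0.
\]
We claim that $\eta$ restricts to a generator of $\Ext^d_{F^\times}(C_c^\infty(F^\times),\Lambda)$. For large $m$, consider the uniform group $K=(1+p^m\OO_F)\ltimes p^m\OO_F\subset B/Z$ and its orbit $X=1+p^m\OO_F$ in the open cell. Both $K\cap N$ and $K\cap T$ act simply transitively on $X$. By its definition, $\eta$ restricts to a generator of $\Ext^d_{K\cap N}(C^\infty(X),\OO)$. Lemma \ref{lem:trans}, applied modulo $\varpi$, shows that the same holds for $K\cap T$. The claim follows, since $C_c^\infty(F^\times)$ is compactly induced from $C^\infty(X)$.

Now take derived coinvariants under a uniformizer of $F$. This identifies the connecting map of the last sequence with the map
\[
\Ext^d_{\OO_F^\times}(C^\infty(\OO_F^\times),\Lambda)\to H^d(\OO_F^\times,\Lambda)
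\]
induced by the constant function. By Assumption \ref{ass}, $\OO_F^\times$ satisfies Poincar\'e duality over $\Lambda$. The map is therefore dual to $H^0(\Lambda)\to H^0(C^\infty(\OO_F^\times))$, which is an isomorphism.
\end{proof}

\subsection{Non-generic case II}

Here $\zeta=1$, so we work with $\overline G=\PGL_2(F)$. We write $I=I_+\oplus I_-$, where $I_+\otimes_R\Lambda=\Ind_B^G\one$. Let $U$ be the trivial representation over $\Lambda$, that is, the object $(L/\OO)[-1]$. Then $U'$ is the Steinberg representation $\St$ over $\Lambda$.

If $\Lambda=\OO$, the condition $[F(\mu_p):F]>2$ says that $\overline G$ has no $p$-torsion. So in all cases the compact open subgroups of $\overline G$ satisfy Poincar\'e duality over $\Lambda$, in dimension $3d$ and with trivial orientation character.

\begin{lemma}\label{lem:duality}
For $\pi\in\cP_\Lambda$, and for $\pi=I_\pm$, composition gives a perfect pairing
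\[
\RHom(\St,\pi)\otimes\RHom(\pi,U)\to\RHom(\St,U)\to\Lambda[-3d-1].
\]
\end{lemma}

\begin{proof}
Let $K_v$ and $K_e$ be the stabilizers of a vertex and an adjacent edge of the tree, and let $\mathrm{sgn}$ be the orientation character of $K_e$. The chain complex of the tree resolves the trivial representation. Its complex of compactly supported cochains has the single cohomology group $H^1_c=\St$. Therefore
\begin{align*}
\RHom(\pi,U)&=\fib\bigl(\RHom_{K_v}(\pi,U)\to\RHom_{K_e}(\pi\otimes\mathrm{sgn},U)\bigr),\\
\RHom(\St,\pi)&=\fib\bigl(R\Gamma(K_e,\pi\otimes\mathrm{sgn})\to R\Gamma(K_v,\pi)\bigr).
\end{align*}
Each map is restriction to $K_v\cap K_e$ followed by corestriction, so the two maps are adjoint under Poincar\'e duality. This gives a duality which is natural in $\pi$. It extends to ind-objects, and by Yoneda's lemma it is induced by composition.
\end{proof}

\begin{proposition}\label{prop:autII}
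$(I_+,I_-,U)$ is a Steinberg triple.
\end{proposition}

\begin{proof}
(S1). Proposition \ref{prop:geom} gives $\REnd(I_\pm)$, $\hb$ and $\hc$. Frobenius reciprocity gives $\hi=\RHom_R(\Lambda,R)$ and $\RHom(U,I_-)=0$. It follows that $\RHom(\St,I_+)=0$ and $\RHom(\St,I_-)=\Lambda[-2d-1]$. Lemma \ref{lem:duality} then gives $\RHom(I_+,U)=0$ and $\hq=\Lambda[-d]$.

By Lazard's comparison with Lie algebra cohomology and the tree, $H^*(\overline G,L)=H^*(\SL_2(F),L)$ is exterior on $d$ classes of degree $3$. If $\Lambda=\OO$, then $p$ is odd and
\[
H^*(\SL_2(F),\F)=\textstyle\bigoplus_{\eta^2=1}H^*(\overline G,\eta\circ\det).
\]
The left side has dimension $2^d$ by assumption, and the summand with $\eta=1$ has dimension at least $2^d$. Hence $H^*(\overline G,\OO)$ is torsion-free and exterior. For both choices of $\Lambda$ we also obtain
\begin{equation}\label{eq:twists}
H^*(\overline G,\eta\circ\det)=0\qquad\text{for quadratic }\eta\neq1.
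\end{equation}

(S2). Let $\pi=I_-\otimes_R\kappa$. Both $\hq$ and $\RHom(I_-,\Ind_B^G\one)$ are isomorphic to $\Lambda[-d]$. So it suffices to show that
\[
\Ext^d_G(\pi,\one)\to\Ext^d_G(\pi,\Ind_B^G\one)=\Ext^d_B(\pi,\one)
\]
is injective over $\kappa$. Let $K\subset K_v$ be a small principal congruence subgroup. Then $\pi|_K$ is a sum of induced representations as in Lemma \ref{lem:trans}, one for each $K$-orbit in $\mathbb P^1(F)$. Thus $\Ext^k_K(\pi,\one)=0$ for $k<d$. By the tree and the Hochschild--Serre spectral sequence, restriction to $K$ is injective in degree $d$.

The restriction of a non-zero class is $K_v$-invariant, so it is non-zero on every orbit. The group $K\cap N$ acts simply transitively on the orbit of the $T$-fixed point of the open cell. By Lemma \ref{lem:trans}, the class remains non-zero on $K\cap N\subset B$.

(S3) is the case $\pi=I_-$ of Lemma \ref{lem:duality}.

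It remains to prove that the triple is standard once $p$ is inverted, which we now assume. The algebra $H=R\Gamma(\overline G,L)$ is commutative, and as such it is free on the $\psi_j$. Tensor product and restriction make the derived categories of $G$, $B$ and $T$ linear over $H$. Each step in the proof of Proposition \ref{prop:geom} commutes with tensoring by perfect $H$-modules, so the triangle there is $H$-linear. The $H$-linear structure on $M\mapsto M^w$ comes from restriction to the normalizer $\widetilde T$ of $T/Z$ in $\overline G$.

Thus $H$ acts on $\REnd(I_\pm)$, $\hb$ and $\hc$, compatibly, through the map of commutative algebras $H\to R\Gamma(\widetilde T,L)$. Since $w$ acts by $-1$ on $H^1(T/Z,L)$, we have $H^3(\widetilde T,L)=0$. As $H$ is free, this map factors through the augmentation $H\to L$.

The action of $\REnd(U)=H$ on $\hi$ is the one given by $H$-linearity, so it factors through $\REnd(I_+)$ and hence through the augmentation. The same then holds for $\hq=\RHom_R(\hi,\hc)$ and for the source of $\beta$. Since $\beta$ is $H$-linear, it comes from a class of degree $0$ in
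\[
\Ext^*_H\bigl((L\otimes_RL)[-3d],H\bigr)=\textstyle\bigwedge^*\ft[1/p].
\]
So $\beta$ is a scalar.
\end{proof}

\subsection{The Casimir operator}

The next result is only needed when $d=2$.

\begin{proposition}\label{prop:casimir}
Let $\Lambda=\OO$. Then $\REnd(I)$ is central at some $y$ which does not contain $\fa$.
\end{proposition}

\begin{proof}
A point $y$ is a character $\chi$. Write the derivative of $\chi^2\zeta^{-1}$ at $1$ as $\sum_\sigma k_\sigma\sigma$, where $\sigma$ runs over the embeddings of $F$. Choose $y$ so that no $k_\sigma$ lies in $\Zp$. The same then holds at $sy$, where $k_\sigma$ becomes $2-k_\sigma$.

Let $\cP_y$ be the thick subcategory generated by the Banach principal series at $y$ and $sy$. Then $\REnd(I)_y$ is the endomorphism algebra of an ind-object of $\cP_y$, so classes in $\HH^0(\cP_y)$ give classes in $\HH^0(\REnd(I)_y)$.

Continuous duality embeds $\cP_y^{op}$ into the derived category of modules over $\OO\lb G\rb[1/p]$ with fixed central character. Indeed, the tree reduces the comparison of $\Ext$ groups to compact open subgroups, whose Iwasawa algebras are Noetherian. The locally analytic distribution algebra $D(G)$ is flat over $\OO\lb G\rb[1/p]$, and $D(G)\otimes\Pi^*=(\Pi^{la})^*$ for admissible $\Pi$ \cite[Thms.~4.11 and 7.1]{ST}.

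We claim that $D(G)\otimes-$ is fully faithful on $\cP_y^{op}$. By Frobenius reciprocity, it is enough to check that, for the two generators $\Pi$, the $N$-cohomology of $(\Pi^{la})^*$ consists of the same two lines as in the proof of Proposition \ref{prop:geom}.

The distributions on the open cell are coinduced from $D(N_0)$. The Koszul complex of a basis of $N_0$ computes the same line in degree $d$ on $D(N_0)$ as on $\OO\lb N_0\rb[1/p]$.

The distributions supported at the closed cell are dual to the germs of analytic functions in variables $z_\sigma$. On germs, an element $\gamma\in N_j$ acts as $\exp(\log\gamma)$, and $\gamma-1$ is $\log\gamma$ times an invertible operator. So the homology of $N_j$ is the homology of its Lie algebra. The generator indexed by $\sigma$ acts by
\[
z^m\mapsto\pm(m_\sigma+k_\sigma)z_\sigma z^m.
\]
The numbers $|m_\sigma+k_\sigma|$ are bounded above and away from $0$. The resulting complex is therefore topologically isomorphic to the Koszul complex of the $z_\sigma$. Dually, the cohomology is spanned by the Dirac distribution, in degree $0$. This proves the claim.

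The Casimir element indexed by $\sigma$ is central in $D(G)$, so it defines a class in $\HH^0(\cP_y)$. It acts on principal series by a multiple of $k_\sigma(k_\sigma-2)$, and this function has non-zero differential at $y$.
\end{proof}

\section{Categorical constructions}\label{sec:rigid}

We now prove that the properties in \S\ref{ss:defs} determine the dg algebras.

\subsection{Obstruction theory}\label{ss:obs}

We use the standard obstruction theory for $A_\infty$-morphisms, relative to a base. Let $\cB\to\cA$ and $\cB\to\cA'$ be maps of dg algebras, and let $Q$ be the $\cB$-bimodule $\cofib(\cB\to\cA)$. The normalized bar--cobar resolution presents $\cA$ as a cellular $\cB$-algebra, with one cell $Q^{\otimes_\cB n}[n-1]$ for each $n\geq1$. (One checks this on the associated graded for the filtration $\cB\subset\cA$, which is the trivial extension $\cB\oplus Q$.)

A map to $\cA'$ from the first stage is a bimodule map $\cA\to\cA'$ under $\cB$. The obstruction to extending from stage $n-1$ to stage $n$ lies in
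\[
O_n=\Ext^{2-n}_{\cB^e}(Q^{\otimes n},\cA').
\]
The extensions are permuted transitively by $\Ext^{1-n}_{\cB^e}(Q^{\otimes n},\cA')$. Changing an extension by $\varphi$ changes the next obstruction by the Hochschild differential $\delta\varphi$, to which the cup square $\varphi\cup\varphi$ is added when $n=1$.

\subsection{Principal series algebras}

\begin{proposition}\label{prop:rigidI}
Let $\cA$ and $\cA'$ be principal series algebras. If $d=2$, assume that $\Lambda=\OO$ and that both are central at a common point $y$. Then $\cA\simeq\cA'$ as dg algebras under $\bR$.
\end{proposition}

\begin{proof}
Take $\cB=\bR$ and $Q=\bR_s[-d]$. By \eqref{eq:koszul} and the condition on $e$, there is a bimodule isomorphism $\cA\simeq\cA'$ under $\bR$. The group $O_n$ sits in an exact sequence
\[
\Ext^{n(d-1)+2}_{\bR^e}(\bR_{s^n},\bR)\to O_n\to\Ext^{(n-1)(d-1)+1}_{\bR^e}(\bR_{s^n},\bR_s).
\]
The left term vanishes for $n\geq2$, because $2d>d+1$. The right term vanishes for $n=2$ by \eqref{eq:koszul}. For $n\geq3$ its degree exceeds $d+1$ unless $(d,n)=(2,3)$. This settles the case $d\geq3$.

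Let $d=2$. There is a single obstruction $o\in O_3=\bR\otimes\bigwedge^3\ft$. Changing the second stage by $h\in\Ext^3_{\bR^e}(\bR,\bR)$ changes $o$ by $\pm(h-s(h))$. As $p$ is odd, it suffices to show that $o+s(o)=0$, and we may check this after completing at $y$.

Let $\widehat R$ be the completed local ring at $y$. The trivial extension there is $\widehat R\otimes\mathcal N$, where $\mathcal N$ is the path algebra of $\bullet\rightleftarrows\bullet$, with arrows of degree $2$, modulo paths of length two. Consider the Hochschild classes of $\mathcal N$ which lower path length by two. The cochains are two maps from paths of length two to vertices and two maps from paths of length three to arrows, and the differential has rank one. So there is one class in degree $-2$ and one class $\nu$ in degree $-1$. The corresponding part of $\HH^2(\widehat R\otimes\mathcal N)$ is
\begin{equation}\label{eq:HH2}
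\widehat R\otimes\textstyle\bigwedge^3\ft\otimes\nu.
\end{equation}
By the first part of the proof, $\cA_y$ is the deformation of $\widehat R\otimes\mathcal N$ given by a class $\mu\otimes\nu$ in this group. Similarly $\cA'_y$ is given by $\mu'\otimes\nu$, and $o+s(o)=\pm(\mu-\mu')$.

A function $f\in\widehat R$ lifts to $\HH^0(\cA_y)$ only if the Gerstenhaber bracket $[\mu\otimes\nu,f]=\pm\iota_{df}\mu\otimes\nu$ vanishes. Now $\mu$ is a polyvector field of top degree over a domain, and by centrality we may take $df\neq0$. So $\mu=0$, and likewise $\mu'=0$.
\end{proof}

\subsection{Steinberg triples}

\begin{lemma}\label{lem:standard}
A Steinberg triple is standard, and $\beta\in\Lambda^\times$.
\end{lemma}

\begin{proof}
We first show that whether $\beta$ is a scalar does not depend on the identifications. The augmentation of a formal $H$ is unique up to homotopy, since $\Lambda[x_1,\dots,x_d]$ vanishes in degree $1$. The map $\beta$ is a scalar exactly when it factors through $\Lambda\otimes_R\Lambda\to\Lambda$. So the only ambiguity is an automorphism of the bimodule $\hi$, which acts on $\hq$ by its inverse transpose.

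The algebra $\Ext^*(\hi,\hi)\cong E$ is generated by Hochschild classes of $R$ and of $H$. Such classes act naturally on bimodules and can be moved across tensor products, and their left and right actions on a diagonal bimodule agree. Each of them can therefore be moved from $\hi$ to $\hq$, in the same way for $\beta$ as for the composition $\hq\otimes_H\hi\to\hc$. Hence automorphisms of $\hi$ do not change $\beta$.

Now let $\Lambda=\OO$. We must produce the identifications integrally. Take a minimal $A_\infty$-model of $H$, and suppose that $m_3,\dots,m_{r-1}$ vanish. Up to a non-zero factor, $[m_r]$ is the leading term of the Kaledin class, which vanishes for the formal algebra $H[1/p]$ \cite{Lun}. The Hochschild cohomology $\bigwedge(\psi_j)\otimes\OO[x_j]$ of the exterior algebra is torsion-free. So $[m_r]=0$, and by induction $H$ is formal.

Next, there is a spectral sequence from $E$ to the $\Ext$ groups between the bimodules $\hi$ and $\OO[-d-1]$. In each degree $E$ is free of finite rank. The spectral sequence degenerates after inverting $p$, by comparison of ranks, and so it degenerates. Thus $1\in E$ survives, and it gives the required isomorphism.

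Finally, the constant term of $\beta$ is the Toda bracket of the generators
\[
U\to I_+[d+1]\to I_-[2d+1]\to U[3d+1].
\]
The first map factors through $I_+\otimes_R\Lambda$. So the bracket is, up to sign, the composition in (S3), which is a unit.
\end{proof}

\begin{theorem}\label{thm:rigidII}
Let $\cA$ and $\cA'$ be the algebras $\REnd(I_-\oplus U\oplus I_+)$ of two Steinberg triples. If $d=2$, assume that $\Lambda=\OO$, and that the two algebras $\REnd(I_+\oplus I_-)$ are central at a common $y$ not containing $\fa$. Then $\cA\simeq\cA'$, compatibly with the three idempotents and with $R\times R$.
\end{theorem}

\begin{proof}
\emph{Step 1: a directed subalgebra.} Let $e_-,e_u,e_+$ be the idempotents, in this order, and let $\cB\subset\cA$ be the upper triangular subalgebra. It consists of $R,H,R$ on the diagonal, together with $\hq$, $\hi$ and $\hc$. By (S2) and Lemma \ref{lem:standard}, $\cB$ is the same for both triples. We apply \S\ref{ss:obs} with this base. We have
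\[
Q=S_+\otimes_R\hb\otimes_RS_-,
\]
where $S_+$ is the left $\cB$-module $R$ supported at $+$, and $S_-$ is the right $\cB$-module $R$ supported at $-$.

Put $\tc=\cofib(\hq\otimes_H\hi\to\hc)$, and
\[
S_+'=\cofib(\cB e_u\otimes_H\hi\to\cB e_+),\qquad S_-'=\cofib(\hq\otimes_He_u\cB\to e_-\cB).
\]
Evaluating at each vertex gives triangles
\begin{equation}\label{eq:res}
\cB e_-\otimes_R\tc\to S_+'\to S_+,\qquad\tc\otimes_Re_+\cB\to S'_-\to S_-.
\end{equation}
In particular $S_-\otimes_\cB S_+=\tc[1]$. Writing $J=\tc[d]$, we obtain
\[
Q^{\otimes n}=S_+\otimes W_n\otimes S_-,\qquad W_n=\hb\otimes J^{\otimes(n-1)}[-(n-1)(2d-1)].
\]
Here and below, unmarked tensor products of bimodules are over $R$.

The complex $\Lambda\otimes_H\Lambda$ is the sum of $\Lambda$ and of free modules in degrees $2,4,\dots$. So $J$ is the direct sum of $\cofib(\Lambda[-d-1]\to R)$ and of modules $\Lambda[-d-2j]$ with $j\geq1$. The map in the first summand generates $\Ext^{d+1}_R(\Lambda,R)$. By the Koszul resolution, each summand is a finite complex of free $R$-modules in degrees $\geq0$, viewed as a symmetric bimodule. Moreover $H^0(\RHom_R(J,R))=\fa$.

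\emph{Step 2: computing maps of bimodules.} Let $M$ be $\cB$ or $\cA'$. For an $R$-bimodule $W$, put
\[
P_M(W)=\RHom_{\cB^e}(S'_+\otimes W\otimes S'_-,M),\qquad P_+(W)=\RHom_{\cB\text{-}R}(S'_+\otimes W,\cB e_+).
\]
By the definition of $S'_\pm$ and the vanishing in (S1),
\begin{align*}
P_+(W)&=\fib\bigl(\RHom_{R^e}(W,R)\to\RHom_{H\text{-}R}(\hi\otimes W,\hi)\bigr),\\
P_{\cA'}(W)&=\fib\bigl(\RHom_{R^e}(W,\hb)\to\RHom_{H^e}(\hi\otimes W\otimes\hq[1],H)\bigr),\\
P_\cB(W)&=\RHom_{H^e}(\hi\otimes W\otimes\hq[1],H)[-1].
\end{align*}
The map in the second line is induced by $\beta$.

By (S2), the right module $e_-M=e_-\cB$ equals $\RHom_R(\cB e_+,\hc)$. Since $S_-e_+=0$, this gives $\RHom_\cB(S_-,e_-M)=0$. So \eqref{eq:res} yields a triangle
\begin{equation}\label{eq:main}
P_+(W\otimes\tc[1])\to\RHom_{\cB^e}(S_+\otimes W\otimes S_-,M)\to P_M(W).
\end{equation}

Because $\beta$ is a unit, both $P_+(R)$ and $P_{\cA'}(\hb)$ are the fibre of a map which on cohomology is the reduction $R\otimes\bigwedge^*\ft\to E$. The multiples of the $x_j$ lie in degrees $\leq d-1$. Hence this fibre has top degree $d+1$, with top cohomology $\fa\otimes\bigwedge^{d+1}\ft\cong\fa$. By the description of $J$ in Step 1, we conclude that
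\begin{equation}\label{eq:top}
P_+(J^{\otimes m})\text{ and }P_{\cA'}(\hb\otimes J^{\otimes m})\text{ have top degree }d+1,\text{ with top cohomology }\fa^{\otimes(m+1)}.
\end{equation}
Tensor powers of $\fa$ are underived in this proof.

\emph{Step 3: the case $d\geq3$.} Apply \eqref{eq:main} with $W=\hb$ and $M=\cB$. By \eqref{eq:top}, the left term has top degree $2-d\leq0$. So $\Ext^1_{\cB^e}(Q,\cB)=E^0$, and the class of the extension $\cB\to\cA\to Q$ is $\pm\beta$. After rescaling $\hb$ by a unit, we obtain a bimodule isomorphism $f:\cA\to\cA'$ under $\cB$.

By \eqref{eq:main} and \eqref{eq:top}, the top degree of $\RHom(Q^{\otimes n},\cA')$ is at most $d+1-(n-1)(2d-1)$. This is less than $2-n$ for all $n\geq2$, unless $d=n=2$. So for $d\geq3$ all $O_n$ vanish, and $f$ lifts to a quasi-isomorphism of algebras.

\emph{Step 4: the case $d=2$.} The only obstruction is a class $o\in O_2=\fa\otimes_R\fa$. Let $\Phi$ be the fibre of $\RHom(Q,\cB)\to P_\cB(\hb)$. We may change $f$ by any $\varphi\in H^0(\Phi)$, and $H^0(\Phi)\cong\fa\otimes_R\fa$ by \eqref{eq:top}.

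The algebra $\cB$ and the bimodule $\cA'$ are standard, so they carry a grading in which $\psi_j$ has weight $1$ and $\hb$ has weight $d$. Both $H^0(\Phi)$ and $O_2$ have weight $-d$. Hence $\varphi\cup\varphi=0$, and $o$ changes by $\delta\varphi$.

To compute $\delta$, we use the description of $\Phi$ which treats the two sides alike. Put $P_-(W)=\RHom_{R\text{-}\cB}(W\otimes S'_-,e_-\cB)$. By \eqref{eq:res}, $\Phi$ is the homotopy fibre product of
\[
P_+(\hb\otimes\tc[1])\longrightarrow\RHom_{R^e}(\tc\otimes\hb\otimes\tc[1],\hc)\longleftarrow P_-(\tc[1]\otimes\hb).
\]
Both arrows are quasi-isomorphisms, by (S2). We identify $H^0(\Phi)$ with $\fa\otimes\fa$ through the middle term, so that the two factors come from the left and right copies of $\tc$.

The cochain $\delta\varphi$ is the difference of two terms. One is the image of the $P_+$-component of $\varphi$ under right multiplication by $\hb$, which is a map $P_+(W)\to P_{\cA'}(W\otimes\hb)$. The other is the image of the $P_-$-component under left multiplication by $\hb$. These maps, like the two arrows above, are natural in $W$ and are quasi-isomorphisms for $W=R$. On top cohomology each is therefore the identity on the factor $\fa$ which comes from $W$, tensored with an automorphism of the other factor. Such an automorphism is a unit of $R$.

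In the first term, $W$ contains the right copy of $\tc$. In the second, it contains the left copy. Consequently
\[
\delta=v\cdot\mathrm{id}+v'\cdot\tau\qquad(v,v'\in R^\times),
\]
where $\tau$ exchanges the factors of $\fa\otimes\fa$.

Now complete at $y$. Then $\hi$ and $\hq$ vanish, and by the proof of Proposition \ref{prop:rigidI} both algebras become $\widehat R\otimes\mathcal N$. The group $O_2$ becomes free of rank one over $\widehat R$. Its quotient by the image of $\delta$ is the group \eqref{eq:HH2}, because the directed subalgebra has no cochains which lower path length by two. That group is also free of rank one. So $\delta$ vanishes at $y$, which means that $v'=-v$.

It follows that the image of $o$ at $y$ does not depend on $f$. Since the completed algebras are isomorphic, this image is zero. Thus $o$ lies in the kernel of the multiplication $\fa\otimes\fa\to\fa^2$. The ideal $\fa$ is generated by a regular sequence, so $\mathrm{Sym}^2\fa=\fa^2$, and this kernel is the image of $\mathrm{id}-\tau$. Hence we can change $f$ so that $o=0$.
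\end{proof}

\section{Geometric interpretation of the blocks}\label{sec:geom}

\subsection{The embedding}

Let $\cP_\fB\subset\cP_\Lambda$ be the thick subcategory generated by the $\Ind_B^GM$ with $M\in\D^b_{fl}(\bR)$, together with the character $\chi_1\circ\det$ when $\chi_2=\chi_1\ve$.

\begin{theorem}\label{thm:block}
Under Assumption \ref{ass}, there is an exact, $\Lambda$-linear, fully faithful functor $\fA_\fB:\cP_\fB\to\D^b_\m(\fX_\fB)$, together with a natural isomorphism $\fA_\fB\circ\Ind_B^G\cong\Eis$.
\end{theorem}

\begin{proof}
Let $X$ be the object $I$ of $\Ind(\cP_\Lambda)$, and let $X'$ be the sheaf $\Eis\bR$ on the model of Proposition \ref{prop:models}. In non-generic case II, add the object $U$ to each. We claim that $\REnd(X)\simeq\REnd(X')$, compatibly with $\bR$.

In the generic case and in non-generic case I, this follows from Propositions \ref{prop:galI}, \ref{prop:galII}, \ref{prop:autI} and \ref{prop:rigidI}. In non-generic case II, it follows from Propositions \ref{prop:galII} and \ref{prop:autII} and Theorem \ref{thm:rigidII}. When $d=2$, Proposition \ref{prop:casimir} supplies the point $y$.

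By Morita theory, the thick subcategories generated by $X$ and $X'$ are equivalent. The equivalence takes $I\otimes_\bR M=\Ind_B^GM$ to $(\Eis\bR)\otimes_\bR M=\Eis M$, and $U$ to $U$. So $\cP_\fB$ lies in the first subcategory, and its image consists of complexes whose cohomology is killed by a power of $\m$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:A} and \ref{thm:B}]
In both settings every block satisfies Assumption \ref{ass}. The categories $\D^b_\m(\fX_\fB)$ are full subcategories of $\D^b_{coh}(\fX)$, or of $\D^b_{coh}(\fX[1/p])$. They have disjoint supports, so they are mutually orthogonal. The $\cP_\fB$ generate $\cP_\Lambda$, and it remains to show that they too are mutually orthogonal.

For two principal series this is Proposition \ref{prop:geom}. For maps from a character to a principal series it is Frobenius reciprocity. For maps in the other direction it then follows from Lemma \ref{lem:duality}. For two characters it is \eqref{eq:twists}. We take $\fA=\bigoplus_\fB\fA_\fB$.
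\end{proof}

\subsection{Images of irreducible representations}\label{ss:irr}

Write $\pi(\chi)=\Ind_B^G(\chi\otimes\zeta\chi^{-1})$. The following is immediate from the construction.

\begin{proposition}\label{prop:irr}
In the coordinates of Proposition \ref{prop:models}, the functor $\fA$ has these values.
\begin{enumerate}
\item In the generic case, $\fA(\pi(\chi_1))=\kappa[b]\langle d\rangle$ and $\fA(\pi(\chi_2))=\kappa[c]\langle-d\rangle$.
\item In non-generic case I, $\fA(\pi(\chi_1))$ is the direct image of $\OO(d)$ from $\SL_2\times^{\check B}\mathrm{Lie}(\check N)^{d+1}_\kappa$.
\item In non-generic case II, with coefficients in $\kappa$,
\[
\fA(\pi(\ve))=\kappa[c]\langle-d\rangle,\qquad\fA(\St)=\kappa[b]\langle d\rangle,\qquad\fA(\one)=\kappa[b]\langle d+2\rangle[1].
\]
\end{enumerate}
\end{proposition}

In (2) there is no higher direct image, because $\OO(d)\otimes\mathrm{Sym}(\OO(2)^{d+1})$ has no $H^1$ on $\mathbb P^1$. So infinite-dimensional irreducible representations go to sheaves, and characters go to sheaves placed in degree $-1$. Setting $d=1$ in (1) and (3) gives the formulas of \cite[\S5]{JNW}.

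\subsection{An analogue of the Montr\'eal functor}\label{ss:montreal}

Let $\mathcal V$ be the universal representation on $\fX$, and put
\[
\mathbf W(\pi)=R\Gamma\bigl(\fX,\mathcal V^{\otimes d}\otimes\fA(\pi)\bigr).
\]
The group $\Gamma_F^d$ acts through the $d$ tensor factors. Over $\Qp$ this formula gives Colmez's functor \cite[\S6.2]{JNW}.

\begin{proposition}
In the setting of Theorem \ref{thm:A}, $\mathbf W$ is $t$-exact. It kills the characters of $G$, and $\mathbf W(\pi(\chi))=(\zeta\ve\chi^{-1})^{\boxtimes d}$.
\end{proposition}

\begin{proof}
On the stack of pairs $(V,\ell)$, the bundle $\mathcal V^{\otimes d}\otimes\mathcal Q^{\otimes d}$ has the subbundle $\ell^{\otimes d}\otimes\mathcal Q^{\otimes d}$, which has weight $0$. The quotient is filtered by positive powers of $\mathcal Q$. These have no cohomology, by the weight argument in the proof of Proposition \ref{prop:galI}. This computes $\mathbf W(\pi(\chi))$. The graded module $\mathcal V^{\otimes d}\otimes\kappa[b]\langle d+2\rangle$ lies in degrees $\geq2$, so $\mathbf W(\one)=0$. Thus $\mathbf W$ sends every irreducible representation to a complex concentrated in degree $0$, and $t$-exactness follows by d\'evissage.
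\end{proof}

\end{document}
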